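# Optimally Fair Coin Flipping Needs Key Agreement in Any Growing Number of Rounds

Claude

*Autonomous unpublished manuscript*

## Abstract

An $r$-round coin-flipping protocol is *optimally fair* if an efficient party cannot bias the other's output by more than $O(1/r)$, even by quitting. Whether such protocols require public-key cryptography is a long-standing question. An implication was known only for a constant number of rounds. We prove that an optimally fair protocol with any polynomially bounded number of rounds $r(\kappa)\to\infty$ implies infinitely-often key agreement, where parties and adversaries are polynomial-size circuits.

Following the idea behind logical induction, we represent an observer's beliefs by prices and test them against efficient traders. We show that, in the absence of key agreement, a fair protocol admits efficient prices on which every efficient trader earns almost nothing over all $r$ rounds together. Such prices never move, although the coin is eventually decided. The main technical step distills a key, at polynomial cost, from an inverse-polynomially small covariance that the prices fail to explain.

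## 1 Introduction

Two people who distrust each other want to flip a coin over the telephone. One of them may see an unwelcome result coming and hang up, and the other must then announce a result anyway. How fair can that result be, and what cryptography does it take?

The first question has a sharp answer. Cleve [3] showed that every $r$-round protocol can be biased by $\Omega(1/r)$. Moran, Naor and Segev [19] achieved $O(1/r)$ using oblivious transfer. From one-way functions alone, the best known bias is $O(1/\sqrt r)$ [1, 3]. This leaves the question of whether optimal fairness is inherently a public-key task.

One would like to answer it by following an observer's probability that the coin lands heads. That probability travels from $1/2$ to $0$ or $1$, so it must take steps of order $1/\sqrt r$. Cleve and Impagliazzo [4] turned such steps into an attack. But their observer knows every consequence of the transcript, including the contents of its ciphertexts. An efficient attacker needs the beliefs of a bounded observer.

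Garrabrant et al. [8] proposed a standard for such beliefs in their work on logical non-omniscience. They treat beliefs as prices and require that no efficient trader, even one that reads the prices, can exploit them. We apply a quantitative form of this standard to protocol transcripts and obtain the following result.

> **Optimally fair coin flipping with $r(\kappa)\to\infty$ rounds implies infinitely-often key agreement.**

Haitner, Makriyannis and Omri [11] proved the corresponding implication for constant $r$, where it holds already at bias $c/\sqrt r$. To our knowledge, no such implication was known for growing $r$. Our theorem places no restriction on how the protocol is built. Thus any construction of such a protocol from one-way functions, black-box or not, would yield infinitely-often key agreement from one-way functions.

Section 2 sets out what a solution should provide.

Section 3 credits the techniques we build on.

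Section 4 defines the criterion and states the main theorems.

Section 5 proves them.

Section 6 describes what remains open.

## 2 Desiderata for a Necessity Theorem

Earlier work suggests four requirements.

**Desideratum 1 (Generality).** *The theorem should apply however the protocol uses its underlying assumptions.* (See Section 4.)

Dachman-Soled et al. [5, 6] ruled out restricted black-box constructions from one-way functions. Maji and Wang removed the restrictions [16], and later ruled out black-box constructions from public-key encryption [17]. These results leave non-black-box constructions open, and they do not derive a primitive from a given protocol.

**Desideratum 2 (Many Rounds).** *The number of rounds should be allowed to grow with the security parameter.* (Discussed in Section 5.6.)

The theorem of [11] meets Desideratum 1, but is confined to constant $r$.

**Desideratum 3 (Fine Precision).** *One efficient forecaster should withstand all efficient tests up to an inverse-polynomial error.* (Discussed in Section 5.4.)

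The proof in [11] uses the forecasters of Haitner, Nissim, Omri, Shaltiel and Silbak [13]. These are improved repeatedly until no efficient test finds a significant error. Each improvement can raise the running time to a power, so the method affords only constantly many improvements, and hence constant precision. We need precision below $1/r$.

**Desideratum 4 (Efficient Distillation).** *A small unexplained covariance should yield a key at polynomial cost, even when the eavesdropper can explain a much larger one.* (Discussed in Sections 5.2 and 5.3.)

Plain repetition [18] is inadequate here. When a fraction $\rho$ of the covariance is unexplained, it produces a usable secret only with probability exponentially small in $1/\rho$.

We meet the first two desiderata for optimally fair protocols. We meet the last two whenever the *difference* between the parties' outputs is hard to predict, and we show that fairness supplies this condition.

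## 3 Additional Related Work

From logical induction [8] we take the criterion and its method of use: a desired property of beliefs is proved by exhibiting a trader who would profit from its failure. The inductor constructed in that work is not efficient, so we need a different existence theorem.

Lemma 5.4.1 is a standard boosting argument, which we include for completeness. Versions appear in work on regularity [21], leakage simulation [15], and outcome indistinguishability [7], where tests may also read the prediction. Section 5.6 follows the broad plan of [4, 11].

Our elementary operations on shared bits are also old. Comparing parities and discarding mismatches is Maurer's advantage distillation [18], in the recursive form of Gander and Maurer [9]. Related procedures are used by Holenstein [14] to amplify key agreement and by Haitner, Mazor, Shaltiel and Silbak [12] to obtain oblivious transfer. Alternating repetition with XOR appears in polarization [20] and in quantum key distribution [10], and recurrence near a threshold appears in entanglement purification [2].

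The new ingredients are Lemma 5.2.1, its consequence Theorem 4.5, and the treatment of rare trades in Lemma 5.5.1.

## 4 The Inexploitability Criterion

Throughout, *efficient* means computed by a family of circuits of size polynomial in the security parameter $\kappa$. Parties and adversaries may use random bits. Numerical outputs are dyadic rationals. A two-party protocol has a fixed message schedule for each $\kappa$, a public transcript $T$, and outputs $a,b\in\{\pm1\}$ for Alice and Bob.

**Definition 4.1 (Key Agreement).** The *error* of a protocol is $\Pr(a\ne b)$. The *advantage* of an eavesdropper $D$ with values in $\{\pm1\}$ is $\mathbb E[aD(T)]$. An efficient protocol is an *infinitely-often key agreement* (io-KA) if there is an infinite set of $\kappa$ on which its error is negligible and every efficient eavesdropper has negligible advantage.

**Definition 4.2 (Optimal Fairness).** An efficient $r(\kappa)$-message protocol with negligible error is an *optimally fair coin flip* if there is a constant $C$ with the following property. Against every efficient opponent who follows the protocol but may quit, the honest party outputs a sign whose mean has absolute value at most $C/r$, for all large $\kappa$.

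We now describe the observer's market.

**Definition 4.3 (Pricing and Trader).** A *pricing* is an efficient function $f(T)\in[-1,1]$. A *trader* is an efficient real-valued function $g(T)$. Its *profit* on a random payoff $z$ is
$$\Pi(g;z)=\mathbb E[2gz-g^2].$$

For $z=y-f$, the trader buys $2g$ shares of $y$ at price $f$ and pays a charge $g^2$ for risk. This charge replaces the bounded-loss requirement of [8]. We will repeatedly use
$$2gz-g^2=z^2-(z-g)^2,\qquad \Pi(g;z+z')=2\Pi(g/2;z)+2\Pi(g/2;z'). \tag{1}$$
In particular, if $|z|\le2$, then clipping $g$ to $[-2,2]$ cannot reduce its profit.

> **Definition 4.4 (The Inexploitability Criterion).** Let $I\subseteq\mathbb N$ be infinite. A payoff $z$ is *$\eta$-inexploitable on $I$* if every trader $g$ has $\Pi(g;z)\le\eta(\kappa)$ for all large $\kappa\in I$.

The criterion includes traders of much larger polynomial size than the pricing they attack. Our first theorem shows that it can nevertheless be met at fine precision. Put $K=10^6$.

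> **Theorem 4.5 (Efficient Inexploitable Prices).** Suppose io-KA does not exist. Let $(T,a,b)$ come from an efficient protocol, and suppose $a-b$ is $\eta$-inexploitable on $I$, where $1/\mathrm{poly}(\kappa)\le\eta\le1$. Then:
>
> 1. Some pricing $f$ has $\mathbb E[(a-f)(b-f)]\le K\eta$ for all large $\kappa\in I$.
> 2. Every efficient $g(T)$ has $\mathbb E[(a-g)(b-g)]\ge-K\eta$ for all large $\kappa\in I$.

To see the meaning of this, put $s=(a+b)/2$ and note that
$$(a-f)(b-f)-(a-f-g)(b-f-g)=2g(s-f)-g^2. \tag{2}$$
So $s-f$ is $2K\eta$-inexploitable: one efficient pricing of $s$ withstands every efficient trader.

> **Theorem 4.6 (Fairness Needs Key Agreement).** If there is an optimally fair coin flip with $r(\kappa)\to\infty$, then io-KA exists.

## 5 Properties of Prices and Protocols

The proof has the following outline.

> Price the bits that the parties would output if the conversation stopped now. Fairness makes their two prices nearly equal, and nearly equal to the price of the final coin. If the prices fail to explain the covariance of the two bits, the parties can distill a key. If they do explain it, then any improvement after the next message would explain too much, and this also gives a key. Without keys, therefore, no message teaches the observer anything about the coin.

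### 5.1 Notation

A *source* is a random triple $(Z,u,v)$ with $u,v\in\{\pm1\}$. Alice holds $u$, Bob holds $v$, and an unbounded eavesdropper holds $Z$. Write
$$\alpha=\mathbb E[u\mid Z],\qquad \beta=\mathbb E[v\mid Z],\qquad c=\operatorname{Cov}(u,v\mid Z),$$
so that
$$\Pr(u,v\mid Z)=\tfrac14\big[(1+\alpha u)(1+\beta v)+cuv\big]. \tag{3}$$
We use four statistics:
$$A=\mathbb E[uv],\qquad R=\mathbb E[c],\qquad H=\mathbb E(\alpha-\beta)^2,\qquad L=\mathbb E(\alpha+\beta)^2.$$
We call $R$ the *residual* and $H$ the *asymmetry*.

A *procedure* turns independent copies of a source into a new source, using coins and public messages. Each copy may be dealt with the parties' roles exchanged. A procedure may depend on the law of the source, but **it never reads $Z$**. The eavesdropper sees every copy of $Z$ and everything public. We allow exact real arithmetic until Section 5.3.

There are three basic operations.

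- **Symmetrize.** A public coin decides whether the roles are exchanged. This preserves $A,R,H$ and makes $(\alpha,\beta,c)$ equal in law to $(\beta,\alpha,c)$.
- **Multiply.** From two copies, output $u_1u_2$ and $v_1v_2$.
- **Compare.** From two copies, announce $u_1u_2$ and $v_1v_2$. If they agree, output $u_1$ and $v_1$. Otherwise retry with fresh copies.

An attempt at Compare succeeds with probability $(1+A^2)/2\ge1/2$. Failed attempts are independent of the retained one, so we omit them from the eavesdropper's view.

A *tree* is a complete binary tree with $N$ leaves in which each level consists entirely of Multiply or entirely of Compare. Alice's leaf bits $\mathbf u$ determine her list of announcements $m(\mathbf u)$ and her output $F(\mathbf u)$. Bob's are $m(\mathbf v)$ and $F(\mathbf v)$. By induction on depth, the retained leaves are distributed as $N$ independent copies conditioned on $m(\mathbf u)=m(\mathbf v)$. The tree uses at most $N^2$ copies in expectation.

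### 5.2 Amplifying the residual

**Lemma 5.2.1 (Proportional Amplification).** *There is an absolute constant $\rho_*>0$ with the following property. If a source has $R=\rho\in(0,\rho_*]$ and $H\le\rho$, then some procedure produces a source with*
$$R'\ge\rho^{249/250},\qquad \frac{H'}{R'}\le\frac HR+\rho^{1/6}.$$
*It uses at most $\rho^{-5}$ copies and arithmetic operations in expectation.*

*Proof.* Implied constants are absolute, and $\rho_*$ is taken sufficiently small.

**Step 1: smoothing.** Symmetrize, and take $n=\lceil\rho^{-4}\rceil$ copies. Put
$$U=n^{-1/2}\sum_j u_j,\qquad V=n^{-1/2}\sum_j v_j.$$
Draw a public uniform angle $\theta$. Using private coins, Alice outputs a sign with mean $\frac12\cos(\theta+U)$, and Bob outputs a sign with mean $\frac12\cos(\theta+V)$.

Let $M_u,M_v$ be the conditional means of $U,V$ given $Z_1,\dots,Z_n$. Define
$$\phi=\theta+\tfrac12(M_u+M_v)\pmod{2\pi},\qquad Y=\tfrac12(M_u-M_v),$$
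$$\nu=1-\mathbb E\alpha^2=1-\mathbb E\beta^2,\qquad w=\tfrac12e^{-\nu/2}.$$
The angle $\phi$ is uniform and independent of $Y$. The variable $Y$ is symmetric about zero, with $4\mathbb EY^2=H$.

For $k,l\in\{-1,0,1\}$,
$$\mathbb E[e^{i(kU+lV)}\mid Z_1,\dots,Z_n]
=\exp\!\Big(i(kM_u+lM_v)-\tfrac12(k^2\nu+l^2\nu+2kl\rho)\Big)$$
up to an error of $L^1$ norm $O(n^{-1/2})$. Indeed, expanding the logarithm of each of the $n$ factors to second order leaves an error $O(n^{-3/2})$ per factor. The average of the conditional variances is within $O(n^{-1/2})$ of its mean in $L^1$.

Up to $L^1$ error $O(\rho^2)$, the new conditional means are therefore $w\cos(\phi\pm Y)$, and the new conditional covariance is
$$\frac{w^2}{2}\big[(e^\rho-1)\cos2Y+(e^{-\rho}-1)\cos2\phi\big]
=\rho w^2\sin^2\phi+O(\rho Y^2+\rho^2).$$

Put $\Delta=\rho^{9/20}$ and $\bar Y=Y\mathbf 1\{|Y|\le\Delta\}$. The variable $Y$ is a sum of independent centered terms bounded by $\rho^2$, with total variance at most $\rho/4$. Bernstein's inequality gives $\Pr(Y\ne\bar Y)\le2\exp(-\rho^{-1/10})$.

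By (3), the smoothed source is thus within total variation $O(\rho^2)$ of the *model source*, which has the same eavesdropper data and
$$\alpha=w\cos(\phi+\bar Y),\qquad \beta=w\cos(\phi-\bar Y),\qquad c=\rho w^2\sin^2\phi. \tag{4}$$

**Step 2: a sensitive tree.** For $x\in[-\frac12,\frac12]^N$, let $\mu_x$ be the law of independent signs with means $x_i$. For a given tree and each possible announcement list $m$, define
$$\pi_m(x)=\mu_x\{m(\mathbf u)=m\},\qquad \psi_m(x)=\mathbb E_{\mu_x}[F(\mathbf u)\mid m(\mathbf u)=m].$$
Put $q_i=w\cos\phi_i$. The *reference law* on $(\phi_1,\dots,\phi_N,m)$ has density proportional to $\pi_m(q)^2$. It describes the tree when $\bar Y$ and $c$ are set to zero in (4). Under this law, define
$$\psi=\psi_m(q),\qquad \gamma=\sum_iw^2\sin^2\phi_i\,\big(\partial_i\psi_m(q)\big)^2,\qquad Q=\mathbb E\psi^2,\qquad G=\mathbb E\gamma.$$
For a single leaf, $Q=G=w^2/2\in[1/22,1/8]$. We compute the effect of adding a level, writing $(\psi_1,\gamma_1)$ and $(\psi_2,\gamma_2)$ for the two subtrees.

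For Multiply, the subtrees remain independent and $\psi=\psi_1\psi_2$. Hence
$$Q_{\rm new}=Q^2,\qquad G_{\rm new}=2QG.$$

For Compare with announced sign $\sigma$, the product law is reweighted by $(1+\sigma\psi_1\psi_2)^2/4$. The total weight is $(1+Q^2)/2$, and
$$\psi=\frac{\psi_1+\sigma\psi_2}{1+\sigma\psi_1\psi_2},\qquad
\frac{\partial\psi}{\partial\psi_1}=\frac{1-\psi_2^2}{(1+\sigma\psi_1\psi_2)^2}.$$
It follows that $Q_{\rm new}=2Q/(1+Q^2)$. The two subtrees contribute equally to $G_{\rm new}$, so
$$G_{\rm new}=\frac{1}{1+Q^2}\,\mathbb E\Big[\gamma_1(1-\psi_2^2)^2\sum_{\sigma=\pm1}(1+\sigma\psi_1\psi_2)^{-2}\Big]
\ge\frac{2G(1-Q)^2}{1+Q^2}.$$
Here we used independence, Jensen's inequality, and the fact that the sum over $\sigma$ is at least $2$.

Thus Multiply doubles $G/Q$, while Compare multiplies it by at least $(1-Q)^2$.

A *cycle* consists of one Multiply, followed by Compare until $Q\ge1/25$. Suppose it starts with $Q\in[1/25,1/8]$. After Multiply, $Q\in[1/625,1/64]$. Each Compare multiplies $Q$ by a factor in $[1.99,2]$, so at most five are needed, and the cycle ends with $Q\in[1/25,2/25]$. The values of $Q$ at which Compare is applied sum to less than $0.09$. The cycle therefore multiplies $G/Q$ by at least $2(1-0.18)>3/2$.

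Use $k=\lfloor\log_{64}\rho^{-1/20}\rfloor$ cycles. Since $\log_{64}(3/2)/20>1/250$, we obtain
$$N\le\rho^{-1/20},\qquad G\ge\tfrac1{25}(3/2)^k\ge2\rho^{-1/250}. \tag{5}$$

**Step 3: both statistics have the same gain.** Run this tree on the model source. In this step, $\alpha$ and $\beta$ denote the vectors of leaf means. Set
$$\chi_i^x(\mathbf u)=\partial_i\log\mu_x(\mathbf u)=\frac{u_i}{1+x_iu_i}.$$
Then $|\chi_i^x|\le2$, and
$$\partial_i\log\pi_m=\mathbb E_{\mu_x}[\chi_i^x\mid m],\qquad
\partial_i\psi_m=\operatorname{Cov}_{\mu_x}(F,\chi_i^x\mid m).$$
These derivatives are $O(1)$, uniformly in $m$ and $N$. Differentiating once more shows the same for every second partial derivative of $\psi_m$.

Fix the eavesdropper's leaf data. By (3), the density of $(\mathbf u,\mathbf v)$ relative to $\mu_\alpha\otimes\mu_\beta$ is
$$\prod_i\big(1+c_i\chi_i^\alpha(\mathbf u)\chi_i^\beta(\mathbf v)\big)
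=1+\sum_ic_i\chi_i^\alpha(\mathbf u)\chi_i^\beta(\mathbf v)+O(N^2\rho^2). \tag{6}$$
Now condition on both parties announcing $m$. The law $\mu_\alpha\otimes\mu_\beta$ remains a product under this conditioning, and (6) holds pointwise. The output's conditional means and covariance are therefore
$$\alpha'=\psi_m(\alpha)+O(N\rho),\qquad \beta'=\psi_m(\beta)+O(N\rho),$$
$$c'=\sum_ic_i\,\partial_i\psi_m(\alpha)\,\partial_i\psi_m(\beta)+O(N^2\rho^2).$$
We have $|\alpha_i-q_i|,|\beta_i-q_i|\le\Delta$ and $\rho\le\Delta^2$. Substituting (4) and expanding about $q$ gives
$$c'=\rho\gamma+O(N^2\rho\Delta), \tag{7}$$
$$\alpha'-\beta'=-2\sum_iw\sin\phi_i\,\sin\bar Y_i\;\partial_i\psi_m(q)+O(N^2\Delta^2). \tag{8}$$

Given the leaf data, the probability that both parties announce $m$ is
$$\pi_m(\alpha)\pi_m(\beta)(1+O(N\rho))=\pi_m(q)^2(1+O(N\Delta)).$$
So, up to a density factor $1+O(N\Delta)$, the retained $(\phi,m)$ has the reference law, and the $\bar Y_i$ are independent of it and of each other, with their original law.

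Under this latter law, the cross terms in the square of the sum in (8) have mean zero, because each $\bar Y_i$ is symmetric. Also $4\mathbb E\sin^2\bar Y_i\le H$. The main terms in (7) and (8) are $O(N\rho)$ and $O(N\Delta)$ pointwise. Hence
$$R'=G\rho+O(N^2\rho\Delta),\qquad H'\le GH+O(N^3\Delta^3).$$
By (5), both errors are $O(\rho^{6/5})$.

**Step 4: returning to the smoothed source.** Each level of the tree takes two copies and conditions on an event of probability at least $1/2$. It therefore increases total variation distance by a factor of at most $8$. Running the tree on the smoothed source changes its output law by $O(N^3\rho^2)=O(\rho^{6/5})$.

The statistics $R$ and $H$ are Lipschitz in total variation. Indeed, if $p(z)\in\mathbb R_+^4$ is the joint density of a source, each is the integral of $\|p\|_1P(p/\|p\|_1)$ for a fixed polynomial $P$, and this function of $p$ has bounded gradient. The actual output thus satisfies
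$$R'=G\rho+O(\rho^{6/5}),\qquad H'\le GH+O(\rho^{6/5}).$$
Together with (5) and $H\le\rho$, this gives both inequalities. The expected cost is $O(nN^2)\le\rho^{-5}$. ∎

The equality of the two gains is essential. In our application the asymmetry is only a constant factor below the residual, so we could not afford to lose a constant factor in every cycle.

### 5.3 Distilling a key

**Theorem 5.3.1 (Polynomial Distillation).** *Let $0<\eta\le1$, and suppose a source satisfies one of the following:*

- **(a)** $A\ge\eta$ and $L\le10^{-5}A$;
- **(b)** $R\ge\eta$ and $H\le R/2$.

*Then for every $\kappa$, some procedure has error at most $2^{-\kappa}$ and gives every eavesdropper advantage at most $2^{-\kappa}$. Its circuit size and number of copies are bounded by a universal polynomial in $\kappa/\eta$.*

*Proof.* **From (b) to (a).** Apply Lemma 5.2.1 repeatedly until the residual exceeds $\rho_*$. Let $\rho_0,\rho_1,\dots$ be the residuals at which it is applied. By taking $\rho_*$ small, we ensure $\rho_{j+1}\ge64\rho_j$ and
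$$\sum_j\rho_j^{1/6}\le2\rho_*^{1/6}\le\tfrac12.$$
So $H\le R$ holds throughout. Since $\rho_j\ge\eta^{(249/250)^j}$, the expected number of copies is at most $\prod_j\rho_j^{-5}\le\eta^{-1250}$. The expected work is likewise polynomial.

Symmetrize the resulting source. It then satisfies
$$\mathbb E\alpha^2=\mathbb E\beta^2=A-R+H/2\le A-\rho_*/2.$$
In particular $A\ge\rho_*/2$. The product of $k$ copies has correlation $A^k$, and its statistic $L$ is at most $4(1-\rho_*/2)^kA^k$. For a suitable absolute constant $k$, this gives (a) with an absolute constant in place of $\eta$.

**From (a) to a weak key.** Multiply both bits by one public uniform sign, and each bit by its own private sign of mean $1/2$. Below, $A,L,\alpha,\beta$ refer to the source before this change. The new bits are uniform and have correlation $A/4$. Their four conditional probabilities are all at least $1/16$, and
$$|p_{++}-p_{--}|=|\alpha+\beta|/4.$$

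Run a tree consisting only of Compare, with $12\le NA<24$. It conditions on all the products $u_iv_i$ being equal. Its error is therefore at most
$$\left(\frac{1-A/4}{1+A/4}\right)^N\le e^{-6}<0.003.$$

Let $P_\pm$ be the law of the eavesdropper's data for one leaf given $u=v=\pm1$. Both conditioning events have probability $p=(1+A/4)/4\ge1/4$. The affinity $B=\int\sqrt{dP_+\,dP_-}$ satisfies
$$1-B=\frac1{2p}\,\mathbb E\big(\sqrt{p_{++}}-\sqrt{p_{--}}\big)^2
\le8\,\mathbb E(p_{++}-p_{--})^2=L/2.$$

Condition on the outputs agreeing, so that $u_i=v_i$ at every leaf. The announcements reveal exactly the products $u_1u_i$, which leave $u_1$ uniform. The two values of $u_1$ then induce product laws on the eavesdropper's data with affinity $B^N$. Their total variation distance is at most
$$\sqrt{1-B^{2N}}\le\sqrt{NL}<0.016.$$
Without the conditioning, the advantage is at most $0.019$.

By Markov's inequality, we may cut off the whole procedure after polynomially many steps, changing its behavior with probability at most $0.001$. Rounding angles and probabilities to $O(\log(2/\eta))$ bits costs at most another $0.001$, since the rounded angles are functions of the exact ones. We now have polynomial-size circuits whose error and advantage are both at most $1/24$.

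**From a weak key to a strong one.** Suppose the error and advantage are at most $d$. Multiply gives error at most $2d$ and advantage at most $d^2$. Take three copies of the result. Alice announces $u_1u_2$ and $u_1u_3$ and outputs $u_1$. Bob outputs the majority of his three estimates of $u_1$.

The error is at most $12d^2$. The advantage is at most $3d^2$, because each $(Z_i,u_i)$ is within total variation $d^2/2$ of a pair whose sign is uniform and independent of $Z_i$. Thus six copies replace $12d$ by $(12d)^2$. Repeating this $\lceil\log_2\kappa\rceil$ times proves the theorem. ∎

### 5.4 Markets that traders can read

We next turn a protocol into a source by pricing its outputs. A *market* is a circuit mapping $T$ to a distribution $p(T)$ on $\{\pm1\}^2$. Its *simulated source* is $(T,\tilde a,\tilde b)$, where $(\tilde a,\tilde b)$ is drawn from $p(T)$. The conditional means $\alpha,\beta$ of this source can be read off the prices.

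**Lemma 5.4.1 (Bounded Traders).** *For every distribution of $(T,a,b)$, size bound $S$, and $\xi\in(0,1)$, there is a market of size $\mathrm{poly}(S,1/\xi)$, with prices of $O(\log(2/\xi))$ bits, such that*
$$\big|\mathbb ED(T,p(T),a,b)-\mathbb ED(T,p(T),\tilde a,\tilde b)\big|\le\xi \tag{9}$$
*for every $[-1,1]$-valued circuit $D$ of size at most $S$.*

*Proof.* Let $X\in\mathbb R^4$ be the indicator vector of $(a,b)$, and start with uniform prices. If $D$ violates (9), let $d(T)\in[-1,1]^4$ list its values on the four outcomes. After a possible change of sign, $\mathbb E\langle X-p,d\rangle>\xi$.

Replace $p$ by the Euclidean projection of $p+\xi d/4$ onto the simplex. This reduces $\mathbb E\|X-p\|^2$ by at least $\xi^2/2-\xi^2/4$. After rounding, the reduction is still at least $\xi^2/8$. So there are at most $8/\xi^2$ updates. Each reuses the wires carrying the old prices and adds $\mathrm{poly}(S,\log(2/\xi))$ gates. ∎

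This market withstands only traders smaller than itself. The absence of key agreement will let us go further.

**Lemma 5.4.2 (No Distillable Market).** *Suppose io-KA does not exist. Fix an efficient protocol and $1/\mathrm{poly}(\kappa)\le\eta\le1$. For sufficiently large polynomials $S$ and $1/\xi$, and all large $\kappa$, the simulated source from Lemma 5.4.1 satisfies neither (a) nor (b) of Theorem 5.3.1.*

*Proof.* Any procedure supplied by Theorem 5.3.1 can be run on real executions of the protocol. Generate in advance all the executions it might need, with both assignments of roles. There is a constant $k$ such that the resulting protocol has size at most $\kappa^k$ and uses at most $\kappa^k$ executions. This $k$ does not depend on the market, because the procedure never evaluates it.

There is a $j$ such that, for all large $\kappa$, no protocol of size $\kappa^k$ has both error at most $\kappa^{-j}$ and advantage at most $\kappa^{-j}$ against all circuits of size $\kappa^j$. Otherwise we could choose such a protocol for each $j$, at parameters $\kappa_1<\kappa_2<\cdots$. These protocols would form an io-KA.

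Take $\xi\le\kappa^{-j-k}/2$. Take $S$ large enough to run any such procedure together with an eavesdropper of size $\kappa^j$.

Suppose the simulated source satisfies (a) or (b), and consider its distillation procedure. Replace the simulated copies by real executions, one at a time. After fixing the other copies and all coins, (9) shows that each replacement changes the error, or the advantage of a given eavesdropper, by at most $\xi$. Both end up at most $2^{-\kappa}+\kappa^k\xi\le\kappa^{-j}$. This contradicts the choice of $j$. ∎

*Proof of Theorem 4.5.* In each use of Lemma 5.4.2, take $\xi\le\eta/100$ and take $S$ large enough for the arithmetic tests below. All inequalities are for large $\kappa\in I$.

For part 1, build a market for $(T,a,b)$. Apply (9) to the test $(\alpha-\beta)(a-b)/4$. It shows that the trader $\alpha-\beta$ earns at least $H-8\xi$ on the real payoff $a-b$. Hence $H\le2\eta$. Since (b) fails, $R<4\eta$.

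Set $f=(\alpha+\beta)/2$. Applying (9) to $(a-f)(b-f)/4$ gives
$$\mathbb E[(a-f)(b-f)]\le R-H/4+4\xi\le5\eta.$$

For part 2, we may clip $g$ to $[-1,1]$, since this can only decrease $(a-g)(b-g)$. Using private coins, let Alice output a sign $u$ with mean $(a-g)/2$, and let Bob output a sign $v$ with mean $(g-b)/2$. This is an efficient protocol, and for every trader $h$,
$$\mathbb E[uv]=-\tfrac14\mathbb E[(a-g)(b-g)],\qquad
\Pi(h;u+v)=\tfrac14\Pi(2h;a-b)\le\eta/4.$$

Build a market for $(T,u,v)$. By (9), the trader $\alpha+\beta$ earns at least $L-8\xi$ on $u+v$, so $L\le\eta$. Since (a) fails, the simulated source has $A<10^5\eta$. Applying (9) to $uv$ gives $\mathbb E[uv]\le10^5\eta+\xi$, which proves part 2. ∎

### 5.5 Rare trades

Fix an optimally fair coin flip with $r\to\infty$, and let $\omega$ be Alice's honest output. Append a message announcing $\omega$, and then empty messages until the number of messages is a power of two. These messages do not affect either party's output. We still call the total $r$, as it has changed by at most a constant factor.

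Let $T_t$ be the first $t$ messages. Let $a_t$ be Alice's output if she receives Bob's messages in $T_t$ and no others. Define $b_t$ in the same way. On *day* $t\in\{0,\dots,r-1\}$, a trader sees $T_{t+1}$.

Either party, knowing $T_{t+1}$, can force the other to output its time-$t$ value. If message $t+1$ is its own, it computes that message and withholds it. Otherwise it reads the message and sends nothing more.

Consequently there is $\varepsilon=O(1/r)$ such that
$$\big|\mathbb E[\zeta\,(y_\tau-\omega)\mathbf 1\{\tau<\infty\}]\big|\le\varepsilon,\qquad y\in\{a,b\}, \tag{10}$$
whenever the decision $\tau=t$ and the stake $\zeta\in[-1,1]$ are computed efficiently from $T_{t+1}$. To see this, quit on day $\tau$ with probability $\max(\zeta,0)$, and compare the victim's mean output with its honest mean. Do the same for $-\zeta$, and subtract. For each polynomial size bound, (10) holds simultaneously for all rules of that size once $\kappa$ is large, since a circuit family can use the worst rule at each $\kappa$.

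Fairness still allows a trader to win a large amount on every day of a few executions. We remove these executions once, in a way that works against all later traders.

**Lemma 5.5.1 (Removing Rare Trades).** *For every constant $\delta>0$, there are an infinite set $I$ and efficient indicators $e_t(T_t)$, with*
$$1=e_0\ge e_1\ge\dots\ge e_r,\qquad \Pr(e_r=0)\to0,$$
*for which the following holds. Define the total profit*
$$\Pi^*(g;z)=\sum_{t<r}\mathbb E\big[e_{t+1}(2g_tz_t-g_t^2)\big].$$
*Then every efficient sequence $g_t(T_{t+1})$ satisfies, along $I$,*
$$\Pi^*(g;y-\omega)\le4\delta+o(1),\qquad y\in\{a,b\}.$$

*Proof.* Consider efficient sequences $h_t=(h_t^a,h_t^b)\in[-1,1]^2$ computed from $T_{t+1}$. Call $h$ *rare* if $\Pr(h_t\ne0\text{ for some }t)\to0$. Put
$$W_\kappa(h)=\sum_{t<r}\mathbb E\big[h_t^a(a_t-\omega)+h_t^b(b_t-\omega)\big].$$
By (10), $W_\kappa(h)\le2\varepsilon r$ for large $\kappa$. Since $\varepsilon r=O(1)$, the number
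$$W^*=\sup_{h\text{ rare}}\ \limsup_{\kappa\to\infty}W_\kappa(h)$$
is finite. Choose a rare $h$ and an infinite $I$ on which $W_\kappa(h)>W^*-\delta$. Let $e_t$ indicate that $h_0=\dots=h_{t-1}=0$.

Now fix $g$ and $y$. We may assume that $|g_t|\le2$ and that $g_t=0$ whenever $e_{t+1}=0$. Let $\lambda$ be a power of two in $[\varepsilon^{1/3},2\varepsilon^{1/3})$. Call a trade *large* if $|g_t|>\lambda$. By (10), applied to each day, the other trades earn at most $2\lambda\varepsilon r=o(1)$ in total.

Let $\tau_k$ be the day of the $k$th large trade, or $\infty$ if there is none. By (10), that trade has expected profit at most
$$4\varepsilon-\lambda^2\Pr(\tau_k<\infty).$$
This is nonpositive if $\Pr(\tau_k<\infty)>4\lambda$. Let $k_0$ be the least $k$ with $\Pr(\tau_k<\infty)\le4\lambda$, and let $g'$ retain only the large trades numbered $k_0$ or higher. Then $g'$ is efficient and rare, and its total profit is at least that of $g$, minus $o(1)$.

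The trader $g'$ acts only on days when $h$ is zero. Adding $g'/2$ to the $y$-coordinate of $h$ therefore gives another rare sequence with values in $[-1,1]^2$. By the definition of $W^*$,
$$\sum_t\mathbb E[g'_t(y_t-\omega)]\le2\delta+o(1)$$
along $I$. So $g'$ has total profit at most $4\delta+o(1)$. ∎

### 5.6 Prices that never move

*Proof of Theorem 4.6.* Suppose io-KA does not exist. Apply Lemma 5.5.1 with $\delta=1/(100K)$. All limits below are along $I$. We have
$$\sum_t\Pr(e_t\ne e_{t+1})=\Pr(e_r=0)=o(1). \tag{11}$$
So exchanging $e_t$ and $e_{t+1}$ in a sum of uniformly bounded terms changes its expectation by $o(1)$.

Define two efficient protocols. Each begins by publicly choosing a uniform $t\in\{0,\dots,r-1\}$.

- **Early.** Run $t$ messages. Output $(a_t,b_t)$ if $e_t=1$, and $(1,1)$ otherwise.
- **Late.** Run $t+1$ messages. Output $(a_t,b_t)$ if $e_{t+1}=1$, and $(1,1)$ otherwise.

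By Lemma 5.5.1 and (1), every efficient $g$ has $\Pi^*(g;a-b)\le16\delta+o(1)$. The difference of the outputs in Late is therefore $\eta$-inexploitable on $I$, with $\eta=17\delta/r$. By clipping and (11), the same holds for Early.

Apply part 1 of Theorem 4.5 to Early. Discard the nonnegative terms with $e_t=0$, and use (11). We obtain efficient prices $f_t(T_t)\in[-1,1]$ with
$$\sum_t\mathbb E\big[e_{t+1}(a_t-f_t)(b_t-f_t)\big]\le17K\delta+o(1).$$

Given any efficient sequence $g_t(T_{t+1})$, apply part 2 to Late, using the function equal to $f_t+g_t$ when $e_{t+1}=1$ and to $1$ otherwise. This gives
$$\sum_t\mathbb E\big[e_{t+1}(a_t-f_t-g_t)(b_t-f_t-g_t)\big]\ge-17K\delta.$$

Put $s_t=(a_t+b_t)/2$. Subtracting and using (2), we find
$$\Pi^*(g;s-f)\le34K\delta+o(1).$$
Lemma 5.5.1, applied to $-g$ and averaged over $y$, gives $\Pi^*(g;\omega-s)\le4\delta+o(1)$. By (1), every efficient $g$ therefore satisfies
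$$\Pi^*(g;\omega-f)\le(68K+8)\delta+o(1)<0.7 \tag{12}$$
for large $\kappa\in I$.

Now put $f_r=\omega$, which is determined by $T_r$. Consider the trader who bets on each day's price change:
$$g_t=f_{t+1}-f_t.$$
Let $t^*$ be the last index with $e_{t^*}=1$. By (1), this trader's profit telescopes:
$$\Pi^*(g;\omega-f)=\mathbb E(\omega-f_0)^2-\mathbb E(\omega-f_{t^*})^2.$$

The transcript $T_0$ is empty, so $f_0$ is a constant. The first term is thus at least $1-(\mathbb E\omega)^2=1-o(1)$. The second is at most $4\Pr(e_r=0)=o(1)$. The profit is at least $1-o(1)$, contradicting (12). ∎

## 6 Discussion

We have shown that optimal fairness requires public-key cryptography, in the form of infinitely-often key agreement, at every growing polynomial round complexity. The constant-round case is the theorem of [11]. Theorems 4.5 and 5.3.1 make no reference to coin flipping, and may help in other settings where constant-precision forecasters are too coarse.

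The result has three limitations.

First, the key agreement is secure for infinitely many parameters, as in [11]. Unlike theirs, our argument is non-uniform: it assumes fairness against circuits and produces parties that are circuits.

Second, we use bias $O(1/r)$, whereas the constant-round theorem tolerates $c/\sqrt r$. The stronger hypothesis is used in Lemma 5.5.1, chiefly to make $W^*$ finite. There is a heuristic reason to expect an obstacle beyond it. If adversaries of size $\kappa^j$ could read a fraction of order $j/r$ of all executions, the bias would barely exceed $O(1/r)$. Yet each larger eavesdropper would have a fresh leak comparable to the residual we distill. We have not turned this observation into a separation.

Third, we obtain key agreement rather than oblivious transfer. Whether optimal fairness in a growing number of rounds implies oblivious transfer is not settled here.

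## References

1. B. Awerbuch, M. Blum, B. Chor, S. Goldwasser, S. Micali. How to implement Bracha's $O(\log n)$ Byzantine agreement algorithm. Manuscript, 1985.
2. C. Bennett, G. Brassard, S. Popescu, B. Schumacher, J. Smolin, W. Wootters. Purification of noisy entanglement and faithful teleportation via noisy channels. *Physical Review Letters*, 1996.
3. R. Cleve. Limits on the security of coin flips when half the processors are faulty. STOC 1986.
4. R. Cleve, R. Impagliazzo. Martingales, collective coin flipping and discrete control processes. Manuscript, 1993.
5. D. Dachman-Soled, Y. Lindell, M. Mahmoody, T. Malkin. On the black-box complexity of optimally-fair coin tossing. TCC 2011.
6. D. Dachman-Soled, M. Mahmoody, T. Malkin. Can optimally-fair coin tossing be based on one-way functions? TCC 2014.
7. C. Dwork, M. Kim, O. Reingold, G. Rothblum, G. Yona. Outcome indistinguishability. STOC 2021.
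8. S. Garrabrant, T. Benson-Tilsen, A. Critch, N. Soares, J. Taylor. A formal approach to the problem of logical non-omniscience. TARK 2017. Full version: *Logical Induction*, 2016.
9. M. Gander, U. Maurer. On the secret-key rate of binary random variables. ISIT 1994.
10. D. Gottesman, H.-K. Lo. Proof of security of quantum key distribution with two-way classical communications. *IEEE Transactions on Information Theory*, 2003.
11. I. Haitner, N. Makriyannis, E. Omri. On the complexity of fair coin flipping. TCC 2018.
12. I. Haitner, N. Mazor, R. Shaltiel, J. Silbak. Channels of small log-ratio leakage and characterization of two-party differentially private computation. TCC 2019.
13. I. Haitner, K. Nissim, E. Omri, R. Shaltiel, J. Silbak. Computational two-party correlation: a dichotomy for key-agreement protocols. *SIAM Journal on Computing*, 2020.
14. T. Holenstein. Key agreement from weak bit agreement. STOC 2005.
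15. D. Jetchev, K. Pietrzak. How to fake auxiliary input. TCC 2014.
16. H. Maji, M. Wang. Black-box use of one-way functions is useless for optimal fair coin-tossing. CRYPTO 2020.
17. H. Maji, M. Wang. Computational hardness of optimal fair computation: beyond Minicrypt. CRYPTO 2021.
18. U. Maurer. Secret key agreement by public discussion from common information. *IEEE Transactions on Information Theory*, 1993.
19. T. Moran, M. Naor, G. Segev. An optimally fair coin toss. TCC 2009.
20. A. Sahai, S. Vadhan. A complete problem for statistical zero knowledge. *Journal of the ACM*, 2003.
21. L. Trevisan, M. Tulsiani, S. Vadhan. Regularity, boosting, and efficiently simulating every high-entropy distribution. CCC 2009.
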